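# Multicolour Ramsey numbers of paths, even cycles and grids: the coefficient is k − 7/8 + o(1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that the $k$-colour Ramsey number of the $n$-vertex path is $(k-1+o(1))n$ for every $k\ge3$. For $k\ge4$ the best known bounds on the coefficient of $n$ were $k-1$ and $k-\frac12$. We disprove the conjecture for all large $k$ and close the gap asymptotically: the coefficient is $k-\frac78+o(1)$ as $k\to\infty$. The same holds for even cycles, for grids, and for all connected bipartite graphs of bounded degree and sublinear bandwidth that have an almost perfect matching.

## 1. Introduction

Let $R_k(H)$ be the least $N$ such that every $k$-colouring of the edges of $K_N$ contains a monochromatic copy of $H$. Let $P_n$ and $C_n$ be the path and the cycle on $n$ vertices.

Gerencsér and Gyárfás [7] proved that $R_2(P_n)=\lfloor(3n-2)/2\rfloor$. Figaj and Łuczak [6] showed that the three-colour Ramsey numbers of paths and even cycles are $(2+o(1))n$. The exact values for large $n$ are due to Gyárfás, Ruszinkó, Sárközy and Szemerédi [9] and to Benevides and Skokan [1]. Mota, Sárközy, Schacht and Taraz [14] extended the two- and three-colour asymptotics to balanced bipartite graphs of bounded degree and small bandwidth, such as grids.

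For $k\ge4$ the best known bounds are
$$(k-1+o(1))n\le R_k(P_n)\le \left(k-\tfrac12+o(1)\right)n,$$
and the same for even cycles. The lower bound comes from affine planes when $k-1$ is a prime power, and from a construction of Sun, Yang, Xu and Li [17] in general. The Erdős–Gallai theorem [5] gives the upper coefficient $k$ (see [13] for cycles). This was improved to $k-k/(16k^3+1)$ by Sárközy [16], to $k-\frac14$ by Davies, Jenssen and Roberts [4], and to $k-\frac12$ by Knierim and Su [10].

The lower bound has been conjectured to be the truth; see [3] for a recent statement, and the discussion in [4]. We show that neither bound is correct for large $k$, and we find the correct constant.

**Theorem 1.** For every $k\ge2$ the limit $\rho_k=\lim_{n\to\infty}R_k(P_n)/n$ exists, and
$$\lim_{k\to\infty}(k-\rho_k)=\frac78 .$$
In particular, $R_k(P_n)=(k-1+o(1))n$ is false for every sufficiently large $k$.

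The same coefficient governs the graphs studied in [14].

**Theorem 2.** For all $k\ge2$, $\Delta\ge1$ and $\gamma>0$ there are $\beta>0$ and $n_0$ such that the following hold for every graph $H$ on $n\ge n_0$ vertices.

(a) If $H$ is bipartite with class sizes differing by at most $\beta n$, and has maximum degree at most $\Delta$ and bandwidth at most $\beta n$, then $R_k(H)\le(\rho_k+\gamma)n$.

(b) If $H$ is connected and has a matching missing at most $\beta n$ vertices, then $R_k(H)\ge(\rho_k-\gamma)n$.

Thus $R_k(H)=(\rho_k+o(1))|V(H)|$ for even cycles and grids. By [2], this also holds for connected bipartite planar graphs of bounded degree that have a perfect matching.

Section 2 uses Łuczak's connected matching method [12] to reduce the problem to one about weighted coverings. Section 3 gives the new construction, and Section 4 proves the matching upper bound by linear algebra. These last two sections are independent of each other.

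Here is where the constant comes from. Measure sets in units of $n/2$. A monochromatic component avoids $P_n$ if all its edges meet a *hub* of size just below $1$. Compared with the Erdős–Gallai count, a vertex loses one unit of degree for each hub containing it. In our construction, half of the vertices lie in one hub and lose $1$. The other half lie in two hubs that overlap in a set of size $\frac12$, and lose $2+\frac12$. The average loss is $\frac74$ units, which is $\frac78n$ vertices. A small reservoir of further vertices makes all other losses negligible.

## 2. Reduction to weighted systems

Let $V$ be a finite set of *points* with positive weights $\mu$. A *part* is a set $C\subseteq V$ with a partition $C=S_C\cup Q_C\cup I_C$ such that
$$2\mu(S_C)+\mu(Q_C)\le2 .$$
We call $S_C$ its *hub*. The part *covers* a pair $(u,v)$ if $u,v\in C$ and either one of them lies in $S_C$ or both lie in $Q_C$.

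A *$k$-system* is a family of parts, each with a colour in $[k]$, such that parts of the same colour are disjoint and every pair $(u,v)\in V^2$ is covered, including those with $u=v$. Let $N_k$ be the supremum of $\mu(V)$ over all $k$-systems. Identity (5) below shows that $N_k\le 2k$.

We may always make the parts of each colour partition $V$, by adding a part with $C=I_C$. We may then merge parts until all but at most one part of each colour satisfy $2\mu(S_C)+\mu(Q_C)>1$. We call this *normalising*.

We prove Theorem 2 with $\rho_k:=N_k/2$. Applied to paths, it shows that this is the limit in Theorem 1.

**Proof of Theorem 2(b).** Take a $k$-system with $\mu(V)>N_k-\gamma$, and let $H$ have matching number $\nu+1$. Replace each point $v$ by $\lfloor\nu\mu(v)\rfloor$ vertices. Give each edge the colour of a part covering the corresponding pair.

A monochromatic copy of $H$ would lie in the blow-up of a single part $C$ of that colour. A matching of that colour there has at most $\nu(\mu(S_C)+\mu(Q_C)/2)\le\nu$ edges. Hence $R_k(H)>\nu\mu(V)-|V|$, which suffices. ∎

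The next lemma handles almost complete graphs. A general reduction of this kind is due to Letzter [11].

**Lemma 3.** For all $k$ and $\gamma>0$ there is $\varepsilon>0$ such that every $k$-edge-coloured graph with $v$ vertices and at least $(1-\varepsilon)v^2/2$ edges has a monochromatic component with fractional matching number greater than $v/(N_k+\gamma)$.

*Proof.* Suppose not, and give each vertex weight $(N_k+\gamma)/v$. By duality and half-integrality, each monochromatic component has a fractional vertex cover with values $1,\frac12,0$ and weighted total at most $1$. Its level sets $S,Q,I$ make the component a part, and these parts cover all edges. After normalising, each colour has at most $2(N_k+\gamma)+1$ parts.

The *type* of a vertex records, for each colour, its part and which of $S,Q,I$ contains it. The number of types is at most some $T=T(k,\gamma)$. Delete the types of weight less than $\gamma/(2T)$. If $\varepsilon$ is small, any two remaining types, equal or not, are joined by an edge. Whether a pair is covered depends only on its types. So we have a $k$-system of weight at least $N_k+\gamma/2$, a contradiction. ∎

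**Proof of Theorem 2(a).** We follow [14] and use this consequence of the blow-up lemma [14, Lemma 2.3].

> For all $d,\Delta>0$ there is $\varepsilon>0$ with the following property. Let disjoint clusters form $(\varepsilon,d)$-regular pairs along a tree, and $(\varepsilon,d)$-super-regular pairs along a matching in that tree. Let $H$ have maximum degree at most $\Delta$ and a homomorphism to the tree that overfills no cluster. Suppose that the ends of edges mapped outside the matching, together with their neighbours, number at most $\varepsilon$ times the size of the smallest cluster. Then $H$ embeds.

Apply the multicolour regularity lemma, with a sufficiently small parameter, to a $k$-coloured complete graph on $\lfloor(\rho_k+\gamma)n\rfloor$ vertices. Give each regular pair its majority colour. Lemma 3 gives a large fractional matching in a monochromatic component of the reduced graph, and we may take it half-integral.

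Halving every cluster turns it into an ordinary matching in a connected graph. We obtain a monochromatic tree of regular pairs on at most $K$ equal clusters, with $K$ independent of $n$. It contains a matching of $r$ edges whose clusters hold at least $(1+\gamma')n$ vertices, where $\gamma'=\gamma'(k,\gamma)>0$. Delete a few vertices to make the matching pairs super-regular, and properly 2-colour the tree.

Choose $L$ large in terms of $K$ and $\gamma'$, and then $\beta$ small. Cut the bandwidth order of $H$ into $L$ almost equal intervals. List the intervals so that, in every initial segment of the list, the two classes of $H$ differ in size by $O(n/L)$. To do so, always take next an interval whose imbalance has sign opposite to the current one, if there is such an interval. Split the list into $r$ almost equal consecutive groups and map these to the $r$ matching edges, respecting the two 2-colourings. Each matching cluster receives $n/(2r)+O(n/L)$ vertices.

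Suppose two intervals that are consecutive in the bandwidth order go to different matching edges. Join these edges by a sequence of at most $K$ tree edges in which successive edges share a vertex. At the end of the first interval, reassign successive segments of $\lceil\beta n\rceil$ vertices to these edges, again respecting the 2-colourings. This gives a homomorphism and moves only $O(KL\beta n)$ vertices. For small $\beta$ the quoted lemma embeds $H$. ∎

It remains to prove that $N_k=2k-\frac74+o(1)$.

## 3. The construction

**Proposition 4.** Let $\ell$ be a positive multiple of $4$. Then $N_k\ge2k-\frac74-\frac4\ell$ for all sufficiently large $k$.

We use two kinds of part. A *star* has a hub of weight at most $1$, a set $I_C$ of *leaves*, and $Q_C=\varnothing$. A *clique* is a part $C=Q_C$ of weight $2$. Two points are *joined* if some part covers them.

Put
$$\delta=1/\ell,\qquad d=\tfrac74+2/\ell .$$
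Let $M$ be an integer that is large in terms of $\ell$. Let $m$ be a multiple of $4\ell$ that is large in terms of $\ell$ and $M$. Every point has weight $1/m$. In this section $k\to\infty$, and implicit constants may depend on $\ell,M,m$.

Choose an integer $\kappa=k^{5/6}+O(1)$ with $\ell\mid k-\kappa$. We call $\kappa$ of the colours *shared*. The point set consists of:

- $(k-\kappa)/\ell$ disjoint *modules*, each of weight $2\ell$ and each with $\ell$ *private* colours;
- a *reservoir* $X$ of weight $x=2\kappa-d-2\delta$, identified with $\mathbb Z_p$, where $p=mx$.

The total weight is $2k-\frac74-\frac4\ell$, as required.

### 3.1. One module

Call the private colours of the module $1,\dots,\ell$. Partition the module into sets $A_1,\dots,A_\ell$ of weight $1$ and $B_1,\dots,B_{2\ell}$ of weight $\frac12$. Fix an ordering $t_1,\dots,t_\ell$ of $0,\dots,\ell-1$ with
$$t_i\equiv i(i+1)/2\pmod 2 .$$
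This is possible because exactly half of the prescribed residues are odd.

The module also uses pairwise disjoint subsets $B_0,B_{2\ell+1},Y_0,\dots,Y_\ell,Z_1,\dots,Z_\ell$ of $X$. Their $O(1)$ points are the *special* points of the module, and their positions are chosen in §3.2. The sets $B_0$ and $B_{2\ell+1}$ have weight $\frac12$, and
$$y_j:=\mu(Y_j)=2M-d+\frac{(\ell-j)^2}2,\qquad z_i:=\mu(Z_i)=2M+\frac{(\ell-i)^2}2+2t_i+i-3 .$$

**Private stars.** For $i\in[\ell]$, colour $i$ has two stars.

- One has hub $A_i$. Its leaves include the sets $A_j$ with $t_j<t_i$.
- One has hub $L_i=B_{2i-1}\cup B_{2i}$. Its leaves include the sets $B_{2j-1}$ with $1\le j<i$.

**Links.** For $0\le j\le\ell$ take a star with hub $B_{2j}\cup B_{2j+1}$. Its leaves are the points of $Y_j$, of all the sets $A_i$, and of the sets $B_{2i}$ with $1\le i<j$. We call these stars *links*. They will receive shared colours.

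These stars cover all pairs inside the module. The stars with hubs $A_i$ cover the $A$–$A$ pairs, and the links cover the $A$–$B$ pairs. For $a\le b$, the pairs in $B_a\times B_b$ are covered by a star with hub $L_i$ if $a$ is odd, and by a link if $a$ is even.

**Cliques.** Let $T_i$ consist of $B_{2\ell+1}$ and the points of the module that lie in neither star of colour $i$:
$$T_i=\bigcup_{t_j>t_i}A_j\ \cup\bigcup_{i<j\le\ell+1}B_{2j-1}\ \cup\bigcup_{j\in[\ell]\setminus\{i\}}B_{2j}.$$
Its weight is $w_i=2\ell-1-t_i-i/2$. By the choice of $t_i$,
$$z_i+w_i=2M+\frac{\ell^2}2-\ell i+2\ell-4+\frac{i(i+1)}2+t_i$$
is an even integer $2c_i$, with $c_i\ge M$.

Partition $T_i\cup Z_i$ into $c_i$ cliques of colour $i$, as follows. Spread the points of the $A$-sets in $T_i$ evenly over $\lfloor c_i/2\rfloor$ cliques, said to have *type A*. Spread the points of the $B$-sets in $T_i$ evenly over the others, which have *type B*. Fill every clique up to weight $2$ with points of $Z_i$. Since $M$ and $m$ are large, each clique meets $T_i$ in weight at most $\ell^{-2}$.

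**Leaves in the reservoir.** For each $i$, partition $X\setminus(Z_i\cup B_{2\ell+1})$ into sets $X_i^A$ and $X_i^L$. Add these as leaves to the stars with hubs $A_i$ and $L_i$ respectively. We require:

1. $X_i^A$ contains every $Y_j$, and the points of $\bigcup_{j\ne i}Z_j$ in cliques of type B.
2. $X_i^L$ contains $B_0$, and the points of $\bigcup_{j\ne i}Z_j$ in cliques of type A.
3. $\mu(X_i^A)=\kappa-d-\delta+\ell-2t_i$.
4. Both sets contain a non-special point in every cyclic interval of a certain bounded length.

To achieve 4, cut $X$ into intervals of large bounded length and give each set one non-special point from each interval. Condition 3 asks for $p/2+O(1)$ points, so it can be met with the remaining points. From 3 and the definitions,
$$\mu(X\setminus X_i^A)=\kappa-\ell+2t_i-\delta,\qquad \mu(X\setminus X_i^L)=\kappa+y_i+\ell+i-\tfrac52-\delta. \tag{1}$$

For any point $u$, let $\sigma(u)$ be the number of links containing it. For $u$ in the module, let $U(u)$ be the set of points of $X$ not yet joined to $u$.

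**Claim 5.** Every point $u$ of the module satisfies
$$\mu(U(u))\le\kappa-\sigma(u). \tag{2}$$

*Proof.* The construction gives the following table.

| $u$ lies in | subsets of $X$ joined to $u$ by stars | number of cliques containing $u$ | $\sigma(u)$ |
|---|---|---|---|
| $A_i$ | $X_i^A,\ B_0,\ B_{2\ell+1}$ | $t_i$ | $\ell+1$ |
| $B_{2i-1}$ | $X_i^L,\ Y_{i-1}$ | $i-1$ | $1$ |
| $B_{2i}$ | $X_i^L,\ Y_i,\ B_{2\ell+1}$ | $\ell-1$ | $\ell-i+1$ |

If $u$ lies in $t$ cliques, they join it to a subset of $\bigcup_jZ_j$ of weight at least $t(2-\ell^{-2})\ge2t-\delta$. By conditions 1 and 2, this subset and the sets in the relevant row are pairwise disjoint. By (1) and $y_{i-1}-y_i=\ell-i+\frac12$, the three rows bound $\mu(U(u))$ by
$$\begin{aligned}
(\kappa-\ell+2t_i)-1-2t_i&=\kappa-(\ell+1),\\
(\kappa+y_i+\ell+i-\tfrac52)-y_{i-1}-2(i-1)&=\kappa-1,\\
(\kappa+y_i+\ell+i-\tfrac52)-y_i-\tfrac12-2(\ell-1)&=\kappa-(\ell-i+1),
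\end{aligned}$$
respectively. ∎

Let $\Pi$ be the set of unordered pairs of distinct special points covered by the cliques and links of the module. Let $\lambda=m(1+\sum_{j=0}^{\ell}y_j)$ be the number of special points lying in its links. Each of them lies in exactly one of its links. The next claim is where $d>\frac74$ is needed.

**Claim 6.** We have
$$|\Pi|\ge m(\lambda+1). \tag{3}$$

*Proof.* A clique of colour $i$ with $f$ points of $T_i$ covers
$$\binom{2m-f}2\ge m(2m-f)-m(f+1)$$
pairs inside $Z_i$. So the cliques of colour $i$ cover at least $m^2(z_i-w_i-c_i/m)$ pairs inside $Z_i$. They also cover at least $m^2(1-\ell^{-2}/2)$ pairs between $B_{2\ell+1}$ and $Z_i$. The first and last links cover the $m^2(y_0+y_\ell)/2$ pairs in $Y_0\times B_0$ and $Y_\ell\times B_{2\ell+1}$. Therefore
$$\frac{|\Pi|}{m^2}-\frac\lambda m\ \ge\ \sum_{i=1}^\ell\Big(z_i-w_i+1-\frac{y_{i-1}+y_i}2\Big)-1-\frac1{2\ell}-\frac1m\sum_{i=1}^\ell c_i .$$
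The $i$th term of the first sum equals $d+3t_i+2i-\frac52\ell-\frac54$. The averages of $t_i$ and $i$ are $(\ell-1)/2$ and $(\ell+1)/2$, so this sum is $\ell(d-\frac74)=2$. For large $m$ the right side is at least $\frac12\ge\frac1m$. ∎

### 3.2. Assembling the modules

**Pairs from different modules.** We use the two-star pattern behind the construction in [17]. Order all private colours. For colours $i<j$ belonging to different modules, add

- $A_i$ to the leaves of $A_j$, and $L_i$ to the leaves of $L_j$;
- $A_j$ to the leaves of $L_i$, and $L_j$ to the leaves of $A_i$.

This covers all pairs from different modules, and parts of each private colour remain disjoint.

**Positions of the special points.** Let $s_0$ be the number of special points of a module, and put
$$D=\left\lfloor\frac{k-\kappa}{\ell p}\right\rfloor=\Theta(\kappa^{1/5}).$$
Choose $(D+1)s_0$ even integers in $[0,p/2]$ whose positive differences are all distinct. A greedy choice works, since at each step only $O(D^3)=o(p)$ values are forbidden. Split them into sets $\Sigma_0,\dots,\Sigma_D$ of size $s_0$, and identify each with the special points of §3.1.

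For each $j\in[D]$ and $a\in\mathbb Z_p$, let one module use $\Sigma_j+a$ as its special points, with the translated identification. Fewer than $p$ modules remain. Let them use distinct translates of $\Sigma_0$.

Every $u\in X$ now lies in a clique, so $(u,u)$ is covered. Also $\sigma(u)\le(D+1)\lambda$.

The copies of $\Pi$ in $\Sigma_1,\dots,\Sigma_D$ determine a set $\mathcal D$ of $D|\Pi|$ distinct positive even differences. By translation invariance, $u$ is joined to $u+b$ for all $u\in X$ and $b\in\mathcal D$. For $u\in X$ define
$$U(u)=\{u+b:\ 1\le b\le p/2,\ b\notin\mathcal D\}.$$
By (3) and $p/2\le m\kappa$,
$$\mu(U(u))\le\kappa-D(\lambda+1)\le\kappa-\sigma(u)-(D-\lambda)\qquad(u\in X). \tag{4}$$

It remains to colour the links and to join every point $u$ to all of $U(u)$, using only the shared colours.

### 3.3. The shared colours

There are $O(\kappa D)$ links. Each has $O(1)$ points and meets $O(D)$ other links. Colour them greedily with shared colours, so that links of one colour are disjoint and each colour is used $O(D)$ times. This is possible because, at each step, $O(D)$ colours are forbidden by intersections and at most $\kappa/2$ colours have been used twice as often as the final average.

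Cut each $U(u)$ into $r(u)=\lceil\mu(U(u))\rceil$ sets of at most $m$ consecutive elements, called the *chunks of $u$*. We have $r(u)=\kappa-O(D)$.

Every chunk lies in a cyclic interval of bounded length. For $u$ in a module this follows from condition 4. For $u\in X$ it holds because $\mathcal D$ contains only even numbers. Regard chunks that are equal as sets as the same chunk. Then there are $O(\kappa)$ chunks in total, and each point lies in $O(1)$ of them.

For each chunk $W$ and shared colour $c$, *mark* $(W,c)$ independently with probability $\theta=\kappa^{-9/10}$. Make two definitions.

- The pair $(W,c)$ is *blocked* if $W$ meets a link of colour $c$, or meets a different chunk marked with $c$.
- The colour $c$ is *free* for $u$ if $u$ lies in no link of colour $c$ and in no chunk marked with $c$.

**Claim 7.** With positive probability, the chunks of every point $u$ can be matched to distinct colours free for $u$, using only marked, unblocked pairs.

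*Proof.* Fix $u$, put $r=r(u)$, and expose the marks on all chunks other than the chunks of $u$. The chunks of $u$ are pairwise disjoint and do not contain $u$. So this exposure determines the free colours of $u$ and all blocked pairs involving chunks of $u$.

By Chernoff's bound, with probability $1-\exp(-\Omega(\kappa^{1/10}))$ every chunk and every colour has $O(\kappa^{1/10})$ exposed marks. Condition on such an outcome. Then $u$ has at least $r$ free colours. If $u$ lies in a module, this follows from (2), since $u$ lies in no chunk. If $u\in X$, it follows from (4), since $\kappa^{1/10}=o(D)$.

Select $r$ free colours, and consider the complete bipartite graph between them and the chunks of $u$. The blocked pairs form a subgraph of maximum degree $O(D)=o(r)$. The other pairs are marked independently with probability $\theta$.

Suppose the marked, unblocked pairs contain no perfect matching. By Hall's theorem, for some $1\le a\le(r+1)/2$ there are sets of sizes $a$ and $r+1-a$, on opposite sides, with no such pair between them. At least $ar/3$ pairs between these sets are unblocked. So the probability of this event is at most
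$$\sum_{a\ge1}2r^{2a}e^{-\theta ar/3}=\exp(-\Omega(\kappa^{1/10})).$$
A union bound over the $O(\kappa^{6/5})$ points finishes the proof. ∎

Fix such marks and matchings. For each marked, unblocked pair $(W,c)$, create a star of colour $c$ with hub $W$. Its leaves are the points $u$ whose matching uses $(W,c)$.

The new hubs of colour $c$ are disjoint from each other and from the links of colour $c$. A new leaf of colour $c$ lies in none of these sets, and is a leaf of only one star of colour $c$. So parts of the same colour are disjoint. Every $u$ is now joined to all of $U(u)$, and we have a $k$-system. This proves Proposition 4. ∎

## 4. The upper bound

**Proposition 8.** $N_k\le2k-\frac74+o(1)$ as $k\to\infty$.

### 4.1. The loss

Consider a normalised $k$-system of weight $N$. Integrals are with respect to $\mu$, and implicit constants are absolute. We regard a symmetric function $F$ on $V^2$ as a self-adjoint operator on $L^2(\mu)$, and write
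$$\operatorname{tr}F=\int F(u,u),\qquad \|F\|^2=\iint F^2,\qquad F(A,B)=\int_A\int_BF .$$
If $P$ is an orthogonal projection of rank $r$, then $|\operatorname{tr}(PF)|\le\sqrt r\,\|F\|$.

Let $h(u)$ and $t(u)$ count the parts with $u\in S_C$ and $u\in Q_C$ respectively. Let $J$ be the constant function $1$ on $V^2$. Let $W_C$ be the indicator of the pairs in $C^2$ with an entry in $S_C$. Thus
$$W_C=\mathbf 1_{S_C}\otimes f_C+f_C\otimes\mathbf 1_{S_C},\qquad f_C=\mathbf 1_C-\tfrac12\mathbf 1_{S_C}.$$
Put
$$W=\sum_CW_C,\qquad G=\sum_C\mathbf 1_{Q_C}\otimes\mathbf 1_{Q_C},\qquad E=G+W-J,\qquad e=E(V,V).$$
Then $G$ is positive semidefinite. Since every pair is covered, $E\ge0$ pointwise. Also $G\le J+E$ pointwise.

As in [10], we track the loss relative to the Erdős–Gallai count. Write $s_C,q_C,j_C$ for the weights of $S_C,Q_C,I_C$. The pairs covered by $C$ have measure $q_C^2+s_C^2+2s_C(q_C+j_C)$, and $\sum_C\mu(C)=kN$. Hence
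$$\Lambda:=N(2k-N)=e+\sum_C\Big[s_C(2-s_C)+q_C(2-2s_C-q_C)+2j_C(1-s_C)\Big]. \tag{5}$$
Every term on the right is non-negative, so $N\le2k$.

We may assume that $N\ge2k-2$, so that $\Lambda\le4k$. It suffices to prove
$$\Lambda\ge\left(\tfrac72-o(1)\right)k. \tag{6}$$
Since $s_C\le1$, identity (5) gives
$$\Lambda\ge e+\sum_Cs_C=e+\int h. \tag{7}$$

A part $C$ joins a point of $Q_C$ to weight at most $2$, and a point of $I_C$ to weight at most $1$. Every point is joined to all of $V$, so
$$t(u)\ge k-2\ \text{ if }h(u)=0,\qquad \mu(C)+t(u)\ge k-2\ \text{ if }h(u)=1\text{ and }u\in S_C. \tag{8}$$

### 4.2. Three lower bounds on multiple covering

The first bound is an analogue of Fisher's inequality.

**Lemma 9.** Let $b$ be the number of parts with $Q_C\ne\varnothing$, and put $T=\sqrt b+k^{2/3}$. Then:

(i) $2b-O(k)\le\int t\le2b$;

(ii) the points with $t(u)>T$ have total weight $O(k^{2/3})$;

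(iii) $e\ge4\sqrt b-o(k)$.

*Proof.* (i) We have $\int t=\sum q_C\le2b$. By normalisation, all but at most $k$ of the parts with $q_C\le\frac12$ have $s_C>\frac14$. By (7) there are therefore $O(k)$ parts with $q_C\le\frac12$. Every other part satisfies
$$2-q_C\le2q_C(2-q_C)\le2q_C(2-2s_C-q_C)+8s_C,$$
and these bounds sum to $O(k)$ by (5). This proves (i). As $\int t\le kN$, it follows that $b=O(k^2)$.

(ii) Suppose that $Y=\{u:t(u)>T\}$ has weight $y>0$. By Cauchy–Schwarz,
$$yT\le\sum_C\mu(Q_C\cap Y)\le\sqrt{b\,G(Y,Y)}\le\sqrt{b(y^2+e)}\le\sqrt b\Big(y+\frac e{2y}\Big).$$
Thus $y^2\le\sqrt b\,e/(2k^{2/3})=O(k^{4/3})$.

(iii) Restrict all operators to the points with $t\le T$ and $h\le\sqrt k$. By (ii) and (7), this discards weight $O(k^{2/3})$. So $\operatorname{tr}G\ge2b-O(k^{5/3})$. On the remaining pairs, $W\le2\sqrt k$ and $E\le T+2\sqrt k$. Consequently
$$\|E\|^2\le\sqrt b\,e+O(k^{5/3}),\qquad \|G\|\le\|J\|+\|E\|=O(k).$$

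Write $W=W'+W''$, where $W'$ collects the parts with $s_C>\frac12$. There are $O(k)$ such parts, so $F:=J-W'$ has rank $O(k)$. If $s_C\le\frac12$, then $W_C(V,V)\le4s_C+2j_C(1-s_C)$. By (5), $W''$ has integral $O(k)$, and so $\|W''\|^2=O(k^{3/2})$. Since $G-F=E-W''$,
$$\|G-F\|\le b^{1/4}e^{1/2}+O(k^{5/6}).$$

Let $P$ be the orthogonal projection onto $\operatorname{im}G\cap\ker F$. This space has dimension at most $b$, and has codimension $O(k)$ in $\operatorname{im}G$. Therefore
$$\operatorname{tr}G\le\operatorname{tr}(PG)+O(\sqrt k)\|G\|=\operatorname{tr}\big(P(G-F)\big)+O(k^{3/2})\le\sqrt b\,\|G-F\|+O(k^{3/2}).$$
We conclude that $2b\le b^{3/4}e^{1/2}+O(k^{11/6})$. This gives (iii) when $b\ge k^{23/12}$. For smaller $b$, (iii) is trivial. ∎

The second bound concerns points that lie in exactly one hub.

**Lemma 10.** Let $C,C'$ be distinct parts of one colour. Let $A\subseteq S_C$ and $A'\subseteq S_{C'}$ consist of points with $h=1$. Then
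$$E(A,A)+E(A',A')\ge2\mu(A)\mu(A').$$

*Proof.* On $A\times A'$ we have $W=0$, and hence $G\ge1$. On $A\times A$ and $A'\times A'$ we have $W\ge1$, and hence $E\ge G$. Since $G$ is positive semidefinite, $G(A,A)+G(A',A')\ge2G(A,A')$. ∎

The third bound concerns points that lie in several hubs. It combines a rank argument in the spirit of Graham and Pollak [8] with the optimisation argument of Motzkin and Straus [15].

**Lemma 11.** Let $B$ be a non-empty set of points with $h\ge2$. If $B$ meets the hubs of at most $r$ parts, then
$$E(B,B)\ge\mu(B)^2/r\ge\mu(B)-r/4 .$$

*Proof.* Choose a probability measure $\nu$ on $B$ minimising $\omega=\sum_{u,v}E(u,v)\nu(u)\nu(v)$. Then $E(B,B)\ge\omega\mu(B)^2$.

By minimality, $\sum_vE(u,v)\nu(v)=\omega$ for every $u$ in the support of $\nu$. We now work in $L^2(\nu)$ on this support. The operator $E$ has non-negative entries and constant row sums $\omega$, so its eigenvalues are at most $\omega$.

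Let $P$ be the orthogonal projection onto the span of the functions $\mathbf 1_{S_C}$. It has rank at most $r$, and $\operatorname{tr}(PW_C)=2\langle\mathbf 1_{S_C},f_C\rangle=\nu(S_C)$. Also $\operatorname{tr}(PG)\ge0$ and $\operatorname{tr}(PJ)\le1$. Hence
$$r\omega\ge\operatorname{tr}(PE)\ge\int h\,d\nu-1\ge1 .$$
This proves the first inequality. The second follows from $(\mu(B)-r/2)^2\ge0$. ∎

### 4.3. Proof of (6)

It suffices to consider a sequence of systems with $k\to\infty$ along which $\sqrt b/k$ tends to a limit $\tau$. By Lemma 9,
$$e\ge(4\tau-o(1))k. \tag{9}$$
So (6) holds if $\tau\ge\frac78$.

Otherwise, (8) shows that for large $k$ every point with $t\le T$ has $h\ge1$. Put
$$V_1=\{u:t(u)\le T,\ h(u)=1\},\qquad V_2=\{u:t(u)\le T,\ h(u)\ge2\},$$
and let $v_1,v_2$ be their weights. By Lemma 9(ii) and (7),
$$v_1+v_2=2k-o(k),\qquad \Lambda\ge2k+v_2+e-o(k). \tag{10}$$
By (9) and (10), we may assume that $\tau<\frac38$.

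Let $A_C=S_C\cap V_1$ and $a_C=\mu(A_C)$. The sets $A_C$ are disjoint and have union $V_1$. Call $C$ *essential* if $A_C\ne\varnothing$. Let $e_i$ be the sum of $E(A_C,A_C)$ over the parts of colour $i$. Then
$$e\ge\sum_ie_i+E(V_2,V_2). \tag{11}$$

Suppose that $C_1,\dots,C_r$ are distinct essential parts of one colour, and that $u_j\in A_{C_j}$. These parts have total weight at most $2k$, so (8) gives
$$rT\ge\sum_{j=1}^rt(u_j)\ge(r-2)k-2r. \tag{12}$$
Taking $r=4$ shows that, for large $k$, each colour has at most three essential parts. If $\tau<\frac13$, taking $r=3$ shows that each colour has at most two.

**Case 1: $\tau<\frac13$.** Let $p_C=\mu(S_C\cap V_2)$, so that $\sum_Cp_C\ge2v_2$. Delete from $V_2$ every hub with $p_C<\frac14$, and apply Lemma 11 to what remains. This gives
$$E(V_2,V_2)\ge v_2-\sum_C\min(p_C,\tfrac14), \tag{13}$$
which also holds trivially if nothing remains.

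Define $\varphi(a)=\min\{\frac74a,\ \frac34(1+a)\}$. For $a,p\ge0$ with $s=a+p\le1$,
$$s(2-s)-\min(p,\tfrac14)\ \ge\ \max\{\tfrac34s,\ a\}\ \ge\ \tfrac52a+\tfrac34p-\varphi(a). \tag{14}$$
For the first inequality, note that the left side is at least $s-p=a$. It is also at least $s(2-s)-\min(s,\frac14)$. This exceeds $\frac34s$ by $s(\frac14-s)$ when $s\le\frac14$, and by $(1-s)(s-\frac14)$ otherwise. For the second inequality, the two expressions in $\varphi$ make the right side equal to $\frac34s$ and $a-\frac34(1-s)$ respectively.

We also have
$$\varphi(a)+\varphi(a')-2aa'\le\tfrac32\qquad(0\le a,a'\le1). \tag{15}$$
Indeed, the left side is affine in each variable on $[0,\frac34]$ and on $[\frac34,1]$. So it suffices to check $a,a'\in\{0,\frac34,1\}$. If one variable is $0$, use $\varphi\le\frac32$. At $(\frac34,\frac34)$, $(\frac34,1)$ and $(1,1)$ the values are $\frac32$, $\frac{21}{16}$ and $1$.

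By (15) and Lemma 10, each colour $i$ satisfies $\sum_{C\text{ of colour }i}\varphi(a_C)-e_i\le\frac32$. The function $s(2-s)$ increases on $[0,1]$, and $s_C\ge a_C+p_C$. So (5), (11), (13) and (14) give
$$\begin{aligned}
\Lambda&\ge\sum_C\Big[s_C(2-s_C)-\min(p_C,\tfrac14)\Big]+v_2+\sum_ie_i\\
&\ge\tfrac52v_1+\tfrac32v_2+v_2-\sum_C\varphi(a_C)+\sum_ie_i\\
&\ge\tfrac52(v_1+v_2)-\tfrac32k=\left(\tfrac72-o(1)\right)k .
\end{aligned}$$

**Case 2: $\frac13\le\tau<\frac38$.** Put $K=k-6-T=(1-\tau+o(1))k$. We claim that each colour $i$ satisfies
$$2\sum_Ca_C-2-e_i\le\frac1K\sum_C\int_{A_C}t, \tag{16}$$
where the sums run over the parts of colour $i$.

If there are at most two essential parts, Lemma 10 bounds the left side by an expression $-2(1-a)(1-a')\le0$.

Suppose there are three, with sets $A_{C_j}$ of weights $a_1,a_2,a_3$. Let $m_j$ be the minimum of $t$ on $A_{C_j}$. By (12), $m_1+m_2+m_3\ge k-6$. Each $m_j$ is at most $T$, so any two of them have sum at least $K$. Applying Lemma 10 to the three pairs gives $e_i\ge a_1a_2+a_1a_3+a_2a_3$. It therefore suffices to show that
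$$2(a_1+a_2+a_3)-2-(a_1a_2+a_1a_3+a_2a_3)\le\frac{a_1m_1+a_2m_2+a_3m_3}K$$
on $[0,1]^3$. Both sides are affine in each $a_j$, so we check the vertices of the cube. With $0,1,2,3$ coordinates equal to $1$, the left side is $-2,0,1,1$. The right side is non-negative, and is at least $1$ in the last two cases. This proves (16).

Summing (16) over the colours, and using (11) and Lemma 9(i), gives
$$2v_1-2k-e\le\frac{2b}K=\Big(\frac{2\tau^2}{1-\tau}+o(1)\Big)k .$$
Substitute $v_1=2k-v_2-o(k)$ and combine with (9). We obtain
$$\frac{2(v_2+e)}k\ge2+4\tau-\frac{2\tau^2}{1-\tau}-o(1)=3+\frac{(3\tau-1)(1-2\tau)}{1-\tau}-o(1)\ge3-o(1).$$
Now (10) gives (6).

In all cases $2k-N=\Lambda/N\ge\frac74-o(1)$, which proves Proposition 8. ∎

**Proof of Theorem 1.** Section 2 shows that the limit $\rho_k$ exists and equals $N_k/2$. Proposition 4 with $\ell$ arbitrarily large, together with Proposition 8, shows that $2k-N_k\to\frac74$. ∎

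## 5. Remarks

The construction does not need $n$ to be very large compared with $k$. For fixed $\ell$ it has $O(k)$ points. So the proof of Theorem 2(b) gives $R_k(P_n)\ge(k-\frac78-\varepsilon)n-O_\varepsilon(k)$ for all $k\ge k_0(\varepsilon)$ and all $n$.

We do not determine $\rho_k$ for any individual $k\ge4$. In particular, we leave open the least $k\ge4$ for which $\rho_k>k-1$.

## References

1. F. S. Benevides and J. Skokan, The 3-colored Ramsey number of even cycles, *J. Combin. Theory Ser. B* 99 (2009).
2. J. Böttcher, K. P. Pruessmann, A. Taraz and A. Würfl, Bandwidth, expansion, treewidth, separators and universality for bounded-degree graphs, *European J. Combin.* 31 (2010).
3. G. Chen, L. Ding, Q. Fan, X. Hu, S. Jiang and C. Wang, Set-coloring Ramsey numbers with multiple intersections, arXiv:2611.15376.
4. E. Davies, M. Jenssen and B. Roberts, Multicolour Ramsey numbers of paths and even cycles, *European J. Combin.* 63 (2017), 124–133.
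5. P. Erdős and T. Gallai, On maximal paths and circuits of graphs, *Acta Math. Acad. Sci. Hungar.* 10 (1959).
6. A. Figaj and T. Łuczak, The Ramsey number for a triple of long even cycles, *J. Combin. Theory Ser. B* 97 (2007).
7. L. Gerencsér and A. Gyárfás, On Ramsey-type problems, *Ann. Univ. Sci. Budapest. Eötvös Sect. Math.* 10 (1967), 167–170.
8. R. L. Graham and H. O. Pollak, On the addressing problem for loop switching, *Bell System Tech. J.* 50 (1971).
9. A. Gyárfás, M. Ruszinkó, G. N. Sárközy and E. Szemerédi, Three-color Ramsey numbers for paths, *Combinatorica* 27 (2007), 35–69.
10. C. Knierim and P. Su, Improved bounds on the multicolor Ramsey numbers of paths and even cycles, *Electron. J. Combin.* 26 (2019); arXiv:1801.04128.
11. S. Letzter, An improvement on Łuczak's connected matchings method, arXiv:2009.03119.
12. T. Łuczak, $R(C_n,C_n,C_n)\le(4+o(1))n$, *J. Combin. Theory Ser. B* 75 (1999).
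13. T. Łuczak, M. Simonovits and J. Skokan, On the multi-colored Ramsey numbers of cycles, *J. Graph Theory* 69 (2012); arXiv:1005.3926.
14. G. O. Mota, G. N. Sárközy, M. Schacht and A. Taraz, Ramsey numbers for bipartite graphs with small bandwidth, *European J. Combin.* 48 (2015); arXiv:1602.05972.
15. T. S. Motzkin and E. G. Straus, Maxima for graphs and a new proof of a theorem of Turán, *Canad. J. Math.* 17 (1965).
16. G. N. Sárközy, On the multi-colored Ramsey numbers of paths and even cycles, *Electron. J. Combin.* 23 (2016), P3.53.
17. Y. Sun, Y. Yang, F. Xu and B. Li, New lower bounds on the multicolor Ramsey numbers $R_r(C_{2m})$, *Graphs Combin.* 22 (2006).
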